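\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,algorithm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\opt}{\text{\textsc{opt}}}
\newcommand{\pack}{\text{\textsc{pack}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title{Online Routing in Undirected Networks\\ with Constant Vertex Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online throughput maximization in undirected networks with capacities on vertices and edges. Each request is a pair of vertices, and on arrival it must be rejected or given a permanent path.

We prove that there is an absolute constant $c$ such that every undirected $n$-vertex network whose capacities are at least $c$ admits a randomized algorithm with competitive ratio $\log^{O(1)} n$. In particular, online vertex-disjoint paths has a polylogarithmic competitive ratio with constant congestion, with no restriction on degrees or topology. For general networks, such a ratio was known for capacities that grow with $n$, while the known ratios for constant capacities were polynomial.
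\end{abstract}

\section{Introduction}
A circuit-switched network serves a call by reserving a path between its ends. Calls arrive one at a time, each vertex and link can carry a limited number of circuits, and a circuit cannot be moved once it is set up. The network must therefore decide which calls to admit, and where to route them, without knowing the future.

How well this can be done depends sharply on the capacities. If they are logarithmic in the number $n$ of vertices, a logarithmic competitive ratio is possible~\cite{AAP}. If they equal one, a polynomial ratio is unavoidable, even with randomization~\cite{BFL}. We address the range in between: does some constant capacity allow a polylogarithmic ratio in every undirected network?

\subsection{Previous Work}
\paragraph{Online Algorithms for General Networks.}
Awerbuch, Azar and Plotkin~\cite{AAP} gave a deterministic $O(\log n)$-competitive algorithm for capacities $\Omega(\log n)$. For capacities at least $c\ge2$, the same method yields the ratio $O(c\,n^{1/(c-1)})$; see Azar and Regev~\cite{AR}. Both algorithms work in directed networks, and hence with vertex capacities. Deterministic algorithms have ratio $n^{\Omega(1/c)}$ already on a line~\cite{AAP}. Bartal, Fiat and Leonardi~\cite{BFL} proved a randomized lower bound of $n^{\Omega(1)}$ for undirected networks with unit capacities. We know of no published subpolynomial ratio for general undirected networks with constant capacities. Table~\ref{tab} summarizes these bounds.

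\paragraph{Online Algorithms for Special Networks.}
With unit edge capacities, randomization gives logarithmic ratios on trees~\cite{ABFR,AGLR} and on meshes~\cite{KT}, and a logarithmic ratio is necessary on a line~\cite{ABFR}. Even and Medina~\cite{EM} obtained polylogarithmic ratios for packet routing with small buffers in uni-directional grids.

\paragraph{Other Related Results.}
The offline problem is much better understood. Following Rao and Zhou~\cite{RZ} and Andrews~\cite{And}, Chuzhoy~\cite{Chu} gave a polylogarithmic approximation with constant edge congestion. Chuzhoy and Li~\cite{CL} reduced the congestion to two, and Chekuri and Ene~\cite{CE} obtained constant vertex congestion. Chalermsook et al.~\cite{CCEL} treated integral concurrent flow with constant edge congestion. These algorithms decompose the graph according to the entire set of requests.

\begin{table}[t]
\centering
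\begin{tabular}{|c|c|c|c|c|}
\hline
Paper & Capacities & Ratio & Det./Rand. & Remarks\\
\hline\hline
\cite{AAP} & $\Omega(\log n)$ & $O(\log n)$ & det. & all networks\\
\cite{AR} & $c\ge 2$ & $O(c\,n^{1/(c-1)})$ & det. & all networks\\
\cite{AAP} & constant $c$ & $n^{\Omega(1/c)}$ & det. & lower bound\\
\cite{BFL} & $1$ & $n^{\Omega(1)}$ & rand. & lower bound\\
Theorem~\ref{thm:main} & a large constant & $\log^{O(1)}n$ & rand. & all undirected networks\\
\hline
\end{tabular}
\caption{Competitive ratios for online throughput maximization.}\label{tab}
\end{table}

\subsection{Our Results}
\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that every undirected $n$-vertex network whose vertex and edge capacities are at least $c$ has a randomized online routing algorithm with competitive ratio $\log^{O(1)}n$.
\end{theorem}

Capacities may be nonuniform or infinite, so networks with only vertex capacities or only edge capacities are included. The algorithm never exceeds a capacity, and never preempts or reroutes a circuit. By the lower bounds above, randomization is necessary and $c$ cannot be $1$. We do not optimize $c$ or the exponent, and we make no claim about running time.

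Theorem~\ref{thm:main} follows from an online counterpart of the theorem of Chekuri and Ene. Put $h=\lfloor\log_2 n\rfloor+1$. Let $\opt_h$ be the largest number of requests that can be routed offline with at most $h$ paths through each vertex.

\begin{theorem}\label{thm:core}
There is an absolute constant $c$ such that every undirected graph with at most $n$ vertices has a randomized online algorithm that puts at most $c$ paths through each vertex and accepts at least $\opt_h/h^{O(1)}$ requests in expectation.
\end{theorem}

\subsection{Techniques}
\paragraph{Packing in a Sketch Graph.}
We pack routes online in a coarse sketch of the network, keep a sparse random sample of the admitted requests, and then choose their actual paths. This order of operations was used for grids in~\cite{EM}, building on~\cite{KT}. Our sketch consists of connected vertex sets, called tiles, and the ports of nonblocking switches. A route may be long, but it is a chain of short stages with many alternatives each. After sampling, every stage has a free alternative with high probability.

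\paragraph{Switches for All Separators at Once.}
We use the separator hierarchy of Long, Pettie and Saranurak~\cite{LPS}, and embed a switch for every large separator. Embedding each level separately would give logarithmic congestion. We achieve constant congestion in total. The construction replaces well-linked clusters by expanders, in the spirit of~\cite{And,Chu,CCEL}, and splits a highly connected graph into random layers, as in~\cite{RZ}. The remaining conflicts are removed with a linkage theorem of Robertson and Seymour~\cite{RS}.

\paragraph{Vertices of Large Degree.}
Shortcutting a path through a hierarchy of vertex separators leaves two subproblems at every level. Haeupler et al.~\cite{HLSW} use this recursion and identify its exponential growth as an obstacle specific to vertex capacities. We let the number of pieces grow, and control their probability of failure instead. Pieces that join the same two separators are treated together. If a few of them find no tile, the others take over their traffic. This costs a factor $1+O(1/\log n)$ in load per level, and the failure probability does not grow.

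\subsection{Organization}
Section~\ref{sec:def} defines the problem. Section~\ref{sec:red} introduces the sketch graph and states the theorem on switches. The algorithm is listed in Section~\ref{sec:alg} and analyzed in Section~\ref{sec:ana}. Section~\ref{sec:sw} constructs the switches, and Section~\ref{sec:gen} derives Theorem~\ref{thm:main}. Three standard proofs are in the appendix.

\section{Problem Definition}\label{sec:def}
\paragraph{The Input.}
An undirected graph $G$, with integral or infinite capacities on its vertices and edges, is known in advance. Requests $(s_1,t_1),(s_2,t_2),\dots$ arrive one by one. Components can be handled separately, so we assume that $G$ is connected.

\paragraph{The Output.}
Each request is immediately rejected, or accepted and assigned an $s_i$--$t_i$ path. A path uses one unit of capacity of each of its edges and vertices, including its ends.

\paragraph{The Objective.}
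An algorithm has competitive ratio $a$ if, for every sequence fixed in advance, the expected number of accepted requests is at least $1/a$ times the offline optimum.

\section{Reduction to Packing Routes}\label{sec:red}
Sections~\ref{sec:red}--\ref{sec:sw} prove Theorem~\ref{thm:core}.

\paragraph{Notation.}
Since $n$ is only an upper bound on $|V(G)|$, we assume that it exceeds a suitable absolute constant. A parameter is \emph{polylogarithmic} if it depends only on $n$ and lies between $1$ and $h^{O(1)}$. An event holds \emph{with high probability} (w.h.p.) if its failure probability can be made smaller than any prescribed power of $1/n$. We only intersect polynomially many such events.

The \emph{congestion} of a family of paths, or of a flow, is the largest amount through a vertex. The set of edges of $H$ that leave $U$ is $\delta_H(U)$. Two vertex sets \emph{touch} if they intersect or are joined by an edge. A \emph{separation} is a pair $(U,W)$ of sets that cover the vertices and have no edge between $U\setminus W$ and $W\setminus U$. Its \emph{order} is $|U\cap W|$.

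\subsection{The Hierarchy}
\begin{lemma}[\cite{LPS}]\label{lem:sep}
Every connected set $\Gamma$ contains a nonempty set $X$ such that the components of $G[\Gamma\setminus X]$ have at most $|\Gamma|/2$ vertices, and every separation $(U,W)$ of $G[\Gamma]$ has order at least $\min\{|X\cap U|,|X\cap W|\}$.
\end{lemma}
A proof is in Appendix~\ref{app:sep}. Apply the lemma to $V(G)$, and recursively to the components. This gives a rooted tree with at most $h$ levels. Each \emph{node} $B$ of the tree has a connected set $\Gamma_B$ and a \emph{core} $X_B\subseteq\Gamma_B$. A node counts as its own ancestor and descendant.

The cores partition $V(G)$. A vertex outside $\Gamma_B$ with a neighbor in $\Gamma_B$ lies in the core of a proper ancestor of $B$. Hence every path has a unique \emph{top} node $A$ such that the path lies in $\Gamma_A$ and meets $X_A$.

For a proper ancestor $A$ of $B$, fix a largest family $M(B,A)$ of disjoint paths that start in $X_B$, end in $X_A$, and lie in $\Gamma_B$ except for their last vertex. The set $Y_B$ of \emph{terminals} of $B$ has one terminal at each vertex of $X_B$, and one at the penultimate vertex of each path of each $M(B,A)$. Distinct terminals may sit at the same vertex. We identify a vertex of $X_B$ with its terminal of the first kind.

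\subsection{Switches}
The following theorem is proved in Section~\ref{sec:sw}.

\begin{theorem}\label{thm:switch}
There are a constant $c_1$ and polylogarithmic $\kappa,d,f,1/p$ with the following properties. Call a node $B$ \emph{large} if $|X_B|\ge\kappa$. The terminals of the large nodes can be partitioned into \emph{blocks} of size at most $d$, and a random set of \emph{candidates} can be chosen among them, so that:
\begin{enumerate}[(i)]
\item The choices in different blocks are independent. Any one or two given terminals are all candidates with probability at least $p^2/2$.
\item W.h.p., all but at most $f$ candidates of each large node can be designated as \emph{ports} with the following guarantee. Suppose that pairwise disjoint sets arrive online, each consisting of one port or of two ports of the same node. Then each set can be given, on arrival, a path of $G$ that contains its ports, and these paths have congestion at most $c_1$.
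\end{enumerate}
\end{theorem}

If the event in (ii) fails, we designate no ports. The analysis uses the distribution of the ports only through the next lemma.

\begin{lemma}\label{lem:ports}
There is a polylogarithmic $\rho$ with the following property. Fix a family of $m$ pairs of terminals, drawn from at most $j$ large nodes, in which each terminal belongs to at most $2h$ pairs. (The two members of a pair may coincide.) W.h.p., the family contains at least $m/\rho-\rho j$ pairwise disjoint pairs of ports.
\end{lemma}
\begin{proof}
Let $\rho=\max\{16hd/p^2,f,h^2\}$. We may assume that $m>\rho^2$. Greedily choose at least $m/(4hd)$ pairs, no two of which meet the same block. Each consists of candidates with probability at least $p^2/2$, independently. By a Chernoff bound, w.h.p.\ at least $m/\rho$ of them do. At most $fj$ of these contain a candidate that is not a port.
\end{proof}

\subsection{The Sketch Graph}
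\emph{Mark} every node independently with probability $q=h^{-4}$. Also choose two depths in $\{0,\dots,h-1\}$ uniformly at random. The marks, the two depths and the candidates are independent. The set $\Gamma_E$ is a \emph{tile} if $E$ has one of the chosen depths, or if $E$ is marked and has no marked proper ancestor. Every vertex lies in at most three tiles.

A \emph{resource} is a tile or a port. We view a port as a one-vertex set. The \emph{sketch graph} has the resources as its vertices. Two resources are adjacent if they touch in $G$, or if they are ports of the same node.

\begin{proposition}\label{prop:detail}
Suppose that pairwise disjoint connected sets of resources arrive online, and that the resources of the $i$th set cover $s_i$ and $t_i$. Then $s_i$--$t_i$ paths in $G$ can be chosen online with congestion at most $c=c_1+3$.
\end{proposition}
\begin{proof}
Within the $i$th set, take a shortest sketch path from a resource containing $s_i$ to a resource containing $t_i$. It has at most two ports of each node. Connect these by Theorem~\ref{thm:switch}(ii). Together with the tiles of the sketch path, the resulting paths form a connected set containing $s_i$ and $t_i$. Each tile is used at most once.
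\end{proof}

\subsection{Online Packing of Routes}
Let $k=h^5$.
\begin{defn}\label{def:route}
A \emph{stage} is a probability distribution $\mu$ on sets of at most $3h$ resources. We write $\mu(r)$ for the probability that the set contains $r$. A \emph{route} for $(s,t)$ consists of a \emph{fixed part} of at most four resources and a list of at most $n$ stages, such that:
\begin{enumerate}[(i)]
\item the resources of the fixed part cover $s$ and $t$;
\item the fixed part, together with any choice of one outcome per stage, is connected in the sketch graph;
\item $\sum_\mu\mu(r)\le1/k$ for every resource $r$, where the sum is over the stages.
\end{enumerate}
The \emph{load} of the route on $r$ is $\sum_\mu\mu(r)$, plus $1$ if $r$ is in the fixed part.
\end{defn}

The exponential prices of~\cite{AAP,BN} give the following lemma, which is proved in Appendix~\ref{app:pack}.

\begin{lemma}\label{lem:pack}
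For each sketch graph there is a deterministic online algorithm \pack\ that admits some of the requests and assigns them routes, with total load $O(h)$ on every resource. If some $m$ requests can be given random routes with total expected load at most $\Lambda$ on every resource, then \pack\ admits at least $m/(1+3\Lambda)$ requests.
\end{lemma}

\section{Outline of the Algorithm}\label{sec:alg}
The sketch graph is built before the first request. Requests are then handled by Algorithm~\ref{alg}. The state of \pack\ is not affected by Steps 2--4.

\begin{algorithm}[H]
\textbf{Upon arrival} of $(s_i,t_i)$:
\begin{enumerate}
\item Pass the request to \pack. If it is not admitted, \textbf{reject} it and stop.
\item Make the request \emph{active} with probability $\varepsilon=h^{-6}$. Otherwise, \textbf{reject} it and stop.
\item Draw $h^2$ independent samples from each stage of its route. The request \emph{claims} its fixed part and all these samples.
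\item If the fixed part, and some sample of every stage, avoid all resources claimed by earlier requests, then \textbf{accept}. Route the request through the fixed part and these samples by Proposition~\ref{prop:detail}. Otherwise, \textbf{reject}.
\end{enumerate}
\caption{The online routing algorithm.}\label{alg}
\end{algorithm}

Accepted requests use disjoint sets of resources, so the congestion is always at most $c$.

\section{Analysis of the Algorithm}\label{sec:ana}
We first show that an active request is likely to be accepted. We then convert a polylogarithmic fraction of an optimal solution into routes.

\subsection{Random Sparsification}
\begin{proposition}\label{prop:round}
For every sketch graph, each request admitted by \pack\ is accepted with probability at least $\varepsilon/2$.
\end{proposition}
\begin{proof}
Condition on the request being active. The total load on a resource is at most $h^2$. Hence the expected number of earlier claims on the fixed part is at most $4\varepsilon h^4=4/h^2$.

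Fix a stage $\mu$ of the request. For an earlier admitted request $j$, with load function $\ell_j$, put $L_j=\sum_r\mu(r)\ell_j(r)$. Since $\sum_r\mu(r)\le3h$, Definition~\ref{def:route}(iii) gives
\[
L_j\le\frac{4+3h}{k}\le\frac4{h^4},\qquad\text{and also}\qquad \sum_jL_j\le3h^3 .
\]
The sum of $L_j$ over active $j$ has mean at most $3/h^3$. By a Chernoff bound, it is w.h.p.\ at most $1/(8h^2)$. Condition on such a set of active requests.

Let $Z$ be the sum of $\sum_{r\in S}\mu(r)$ over all fixed parts and samples $S$ of earlier active requests. Its terms are independent and at most $3h/k$, and its mean is at most $1/8$. Thus $Z\le1/2$ w.h.p. A sample of $\mu$ meets an earlier claim with probability at most $Z$. So w.h.p.\ one of the $h^2$ samples is free. A union bound over the stages completes the proof.
\end{proof}

\subsection{Decomposing the Optimal Paths}
\paragraph{Notation.}
Let $\cO$ be a family of $\opt_h$ paths of congestion at most $h$ that serve distinct requests. We use polylogarithmic parameters $\xi$, $K$ and $K'$. They are chosen in this order, each sufficiently large in terms of $h,\kappa,\rho$ and its predecessors. Nothing in this subsection is random.

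\paragraph{Segments and Records.}
Let $A$ be a proper ancestor of $B$. A \emph{segment of type $(B,A)$} is a path between $X_B$ and $X_A$ whose inner vertices lie in $\Gamma_B\setminus X_B$.

Let $Q$ be a path in $\Gamma_B$ that meets $X_B$ exactly in its last vertex. Its \emph{records} $C_0,C_1,\dots,B$ are defined as follows. The core of $C_0$ contains the first vertex of $Q$. The core of $C_{i+1}$ contains the first vertex of $Q$ outside $\Gamma_{C_i}$. Thus $C_{i+1}$ is a proper ancestor of $C_i$. We say that $Q$ \emph{reaches} a record $C$ at its first vertex in $X_C$. Before reaching $C_{i+1}$, the path stays in $\Gamma_{C_i}$ and visits $X_{C_i}$. The subpath from the last such visit to the vertex where it reaches $C_{i+1}$ is a \emph{step} of $Q$. It is a segment of type $(C_i,C_{i+1})$.

\paragraph{Tracked Segments.}
A path of $\cO$ with top $A$ has two \emph{halves}. Each runs from an end of the path to the first vertex of $X_A$ that it meets. We \emph{track} all steps of all halves.

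Further segments are tracked as we process the nodes $B$ in order of increasing depth. For a proper ancestor $A$ of $B$, let $m$ be the number of tracked segments of type $(B,A)$. Segments of different paths of $\cO$ count as different. The pair $(B,A)$ is \emph{thick} if $m\ge K$. We treat the segments of a thick pair as follows.

\begin{enumerate}
\item Remove from each segment its end $u\in X_A$. What remains is a path $Q$ directed toward $X_B$. A descendant $C$ of $B$ is \emph{heavy} if at least $m/\xi$ of these paths start in $\Gamma_C$, and \emph{light} otherwise. The heavy nodes form a subtree rooted at $B$, with at most $\xi h$ nodes.
\item Let $C$ be the first heavy record of $Q$, reached at $x$. The \emph{head} of the segment is its subpath from $u$ to $x$. Its \emph{ascent} is the list of records from $C$ to $B$. If the head is not a single edge, let $E$ be the record preceding $C$. Then $E$ is light, and the interior of the head lies in $\Gamma_E$.
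\item Discard a segment if some consecutive pair of its ascent is consecutive in fewer than $m/(\xi h^3)$ ascents. There are at most $\xi h^2$ possible pairs, so at most $m/h$ segments are discarded.
\item Group the remaining segments whose heads are not edges by the pair $(E,C)$. A group is \emph{big} if it has at least $K$ members. A remaining segment that is not in a big group is \emph{loose}. The pair $(B,A)$ is \emph{direct} if at least $3m/h$ segments are loose. Otherwise it is \emph{composite}, and at least $(1-4/h)m$ segments are in big groups.
\item If $(B,A)$ is composite, we derive and track two new segments from each member of a big group $(E,C)$. One runs from $u$ to the first visit to $X_E$, and has type $(E,A)$. The other is the step of type $(E,C)$. Both $(E,A)$ and $(E,C)$ thereby become thick.
\end{enumerate}

Since $E$ is deeper than $B$, all tracked segments of a type are known when that type is processed.

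\begin{proposition}\label{prop:track}
\begin{enumerate}[(i)]
\item Each vertex lies on at most $2h$ tracked segments of one type, and on at most $2h^2$ in all.
\item Both nodes of a thick pair are large.
\item Suppose that $C',C''$ are consecutive in $a$ ascents of a thick pair, and that one of these belongs to a remaining segment. Then
\[
|M(C',C'')|\ge\frac a{2h}\ge\frac K{2\xi h^4}\ge\max\{\kappa,4\rho^2\}.
\]
In particular, all nodes in the ascent of a remaining segment are large.
\end{enumerate}
\end{proposition}
\begin{proof}
On one path of $\cO$, the tracked segments form a forest under derivation. Segments that are incomparable in this forest are edge-disjoint. Along a chain, the first node of the type becomes strictly deeper. This gives (i). By (i), both cores of a thick pair have at least $K/(2h)\ge\kappa$ vertices, which gives (ii). In (iii), the $a$ steps of type $(C',C'')$ have congestion at most $2h$, so Menger's theorem gives the first inequality. The others follow from Step 3 and the choice of $K$.
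\end{proof}

\subsection{Safe Pairs}
We define safety from the bottom of the hierarchy upward. Consider a thick pair $(B,A)$ with $m$ segments.
\begin{itemize}
\item Suppose that the pair is direct. A loose segment is \emph{good} if its head is an edge, or if $E$ is marked and no node strictly between $E$ and $B$ is marked. The pair is \emph{safe} if at least $qm/(2h)$ segments are good.
\item Suppose that the pair is composite. A member of a big group $(E,C)$ is \emph{good} if $E$ and all nodes strictly between $E$ and $B$ are unmarked, and both $(E,A)$ and $(E,C)$ are safe. The pair is \emph{safe} if at least $(1-8/h)m$ segments are good.
\end{itemize}
The safety of $(B,A)$ depends only on the marks of proper descendants of $B$.

\begin{lemma}\label{lem:safe}
Every thick pair is unsafe with probability at most $2/h^2$.
\end{lemma}
\begin{proof}
We use induction, starting from the deepest nodes. Call a segment \emph{blocked} if its head is not an edge and some heavy node strictly between $E$ and $B$ is marked. This has probability at most $hq=h^{-3}$. By Markov's inequality, more than $m/h$ segments are blocked with probability at most $h^{-2}$. Fix marks of the heavy nodes for which at most $m/h$ are blocked.

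Consider an unblocked segment whose head is not an edge. Whether it is good now depends only on the marks in the subtree of the highest light ancestor of $E$. Distinct such subtrees are disjoint, and each accounts for fewer than $m/\xi$ segments. The counts below are therefore sums of independent variables bounded by $m/\xi$.

In a direct pair, at least $2m/h$ loose segments are unblocked. Each is good with probability at least $q(1-hq)\ge q/2$. Fewer than $qm/(2h)$ are good with probability at most $e^{-q\xi/(8h)}$.

In a composite pair, each unblocked member of a big group fails to be good with probability at most $hq+4/h^2\le1/h$, by induction. More than $3m/h$ fail with probability at most $e^{-\xi/h}$. Otherwise, at least $(1-4/h-1/h-3/h)m$ segments are good.

Both exponential bounds are at most $h^{-2}$ by the choice of $\xi$.
\end{proof}

A thick pair $(B,A)$ is \emph{usable} if it is safe and no ancestor of $B$ is marked. In a usable direct pair, the set $\Gamma_E$ of a good segment is a tile.

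\subsection{From Usable Pairs to Stages}
From now on, we apply Lemma~\ref{lem:ports} to polynomially many families that are determined by $\cO$, the marks and the chosen depths. We assume that all these applications succeed, and account for the exceptional event at the end.

The last edge of a path of $M(C',C'')$ joins a terminal of $C'$ to a terminal of $C''$. Call it a \emph{link} if both are ports. By Lemma~\ref{lem:ports}, every pair in Proposition~\ref{prop:track}(iii) has at least $|M(C',C'')|/(2\rho)$ links.

A stage \emph{joins} two nodes, called its ends, if each of its outcomes is connected in the sketch graph and contains a port of both nodes. \emph{Expanding} a usable pair $(B,A)$ produces a random chain of stages from $A$ to $B$, as follows.

\paragraph{Direct Pairs.}
Apply Lemma~\ref{lem:ports} to the ends $(u,x)$ of the heads of the good segments. They belong to at most $\xi h+1$ large nodes. Since $m\ge K$, we can select at least $qm/(4h\rho)$ good segments whose pairs $(u,x)$ are disjoint pairs of ports.

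The expansion is a single stage. This stage picks a selected segment uniformly at random. Its outcome consists of $u$, $x$, the tile $\Gamma_E$ if the head is not an edge, and the ports of a uniformly random link for each consecutive pair of the ascent. It joins $A$ and $B$.

\paragraph{Composite Pairs.}
Pick a good segment uniformly at random, and let $(E,C)$ be its group. Expand $(E,A)$ and $(E,C)$ recursively, to obtain a chain from $A$ through $E$ to $C$. If $C\ne B$, append a stage that takes a uniformly random link for each consecutive pair of the ascent. This stage joins $C$ and $B$.

\begin{proposition}\label{prop:spread}
Every stage $\mu$ above satisfies $\mu(r)\le1/(2hk)$ for all $r$. If it can contain a port or the tile of a node $D$, then one of its ends is an ancestor of $D$.
\end{proposition}
\begin{proof}
A port is used as $u$ or $x$ with probability at most $4h\rho/(qK)$. A tile $\Gamma_E$ serves fewer than $m/\xi$ segments, because $E$ is light. So it is used with probability at most $4h\rho/(q\xi)$. Given the ascent, a port is in the links of at most two consecutive pairs. By Proposition~\ref{prop:track}(iii), it is used in this way with probability at most $8\rho\xi h^4/K$. The bound follows from the choice of $\xi$ and $K$. Finally, every resource of a stage belongs to one of its ends or to a descendant of its end $B$.
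\end{proof}

\begin{proposition}\label{prop:load}
Take any set of steps of halves whose types are usable, and expand the type of each step once. The total expected load of the resulting stages on every resource is at most $h^{O(1)}$.
\end{proposition}
\begin{proof}
Charge each expansion to the tracked segment that caused it, which is either one of the given steps or a derived segment. Put $w_j=(1-8/h)^{-j}$, and note that $w_j=O(1)$ for $j\le h$. We claim that a segment of type $(B,A)$, with $B$ at depth $j$, has expected charge at most $w_j$. This holds for steps of halves. If it holds for the $m$ segments of a usable composite pair, then this pair is expanded at most $w_jm$ times in expectation. Each good segment is picked at most $w_{j+1}$ times in expectation, and this bounds the charge of the two segments derived from it. The claim follows by induction on depth.

It follows that every segment of a direct or composite pair is picked at most $W=O(h\rho/q)$ times in expectation. We bound the three ways of using a resource.
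\begin{itemize}
\item A port is an end of at most $2h^2$ heads, which contribute $2h^2W$.
\item A tile $\Gamma_E$ serves at most $h^2$ pairs $(B,A)$. In each, it serves at most $h$ groups of fewer than $K$ segments. This contributes $h^3KW$.
\item Within one pair $(B,A)$, let $C',C''$ be consecutive in $a$ ascents. Each of their links receives at most $2\rho Wa/|M(C',C'')|\le4h\rho W$. A port of $D$ is affected by at most $h^2$ pairs $(B,A)$, since $B$ must be an ancestor of $D$. For each of them, the port lies in at most one link to each of the at most $\xi h$ heavy nodes. This contributes $4h^4\xi\rho W$.\qedhere
\end{itemize}
\end{proof}

\subsection{Putting Things Together}
\begin{proposition}\label{prop:serve}
There is a set of requests, depending on the sketch graph and of expected size at least $\opt_h/h^{O(1)}$, that can be given random routes with total expected load $h^{O(1)}$ on every resource.
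\end{proposition}
\begin{proof}
Consider the $m$ paths of $\cO$ with a given top $A$. If $m<K'$, serve them by the route with fixed part $\{\Gamma_A\}$ and no stages whenever $\Gamma_A$ is a tile. This happens with probability at least $1/h$.

Suppose that $m\ge K'$. Then $A$ is large. Call a descendant $C$ of $A$ \emph{crowded} if at least $K'$ of the $2m$ halves start in $\Gamma_C$. There are at most $2mh/K'$ crowded nodes, and $A$ is one of them. For each half, let $C$ be its first crowded record, reached at $x$, and let $E$ be the preceding record, if there is one. Call the steps from $C$ onward \emph{late}.

Discard a path if it has a late step whose type is shared by fewer than $K$ halves. This discards at most $2mh^2K/K'\le m/2$ paths. For the other paths, the types of all late steps are thick, and the nodes $C$ are large.

Call a remaining path \emph{lucky} if the types of all its late steps are usable and, for $i=1,2$, the node $E$ of its $i$th half, if it exists, has the $i$th chosen depth. By Lemma~\ref{lem:safe}, this has probability at least
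\[
h^{-2}\bigl(1-2h(2/h^2+hq)\bigr)\ge1/(2h^2).
\]
Serve a lucky path if the vertices $x$ of both halves are ports. By Lemma~\ref{lem:ports}, the number served is at least the number of lucky paths divided by $\rho$, minus $2mh\rho/K'$. The mean of this lower bound is at least $m/(8h^2\rho)$, provided that $K'\ge16h^3\rho^2$.

The fixed part of the route consists of the two ports $x$ and the at most two tiles $\Gamma_E$. Expanding the types of all late steps gives a chain of stages between the two nodes $C$. Erase the loops of this chain, so that each node is an end of at most two stages. Ports of one node are adjacent, so Definition~\ref{def:route}(ii) holds. By Proposition~\ref{prop:spread}, a resource can occur in at most $2h$ stages, and Definition~\ref{def:route}(iii) follows.

Proposition~\ref{prop:load} bounds the load of the stages over all tops $A$. A port is in at most $h$ fixed parts. A tile $\Gamma_E$ is in fewer than $K'$ fixed parts for each ancestor $A$ of $E$.

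If an application of Lemma~\ref{lem:ports} fails, we serve nothing. This lowers the expected number of served requests by at most $\opt_h/n$, which is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Proposition~\ref{prop:serve} and Lemma~\ref{lem:pack}, the expected number of requests admitted by \pack\ is at least $\opt_h/h^{O(1)}$. By Proposition~\ref{prop:round}, each is accepted with probability at least $h^{-6}/2$. Proposition~\ref{prop:detail} bounds the congestion.
\end{proof}

\section{Construction of the Switches}\label{sec:sw}
This section proves Theorem~\ref{thm:switch}. We divide the large nodes into classes that no small cut separates. We embed all switches of one class together, and then make the embeddings of different classes disjoint.

\subsection{Preliminaries}
A \emph{model} of a graph $J$ in a graph $H$ assigns to each vertex of $J$ a connected \emph{branch set} in $H$, so that the branch sets of adjacent vertices touch. Its \emph{overlap} is the largest number of branch sets that share a vertex. Overlaps multiply when models are composed. Paths in $J$ lift to paths in $H$ between prescribed vertices of the end branch sets, and the congestion grows by at most a factor of the overlap.

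We use the standard grouping technique (see, e.g.,~\cite{CKS}). Let a connected graph have degrees at most $\Delta\ge2$, vertex weights at most $g$, and total weight at least $g$. Then it has a partition into connected \emph{groups} of weight between $g$ and $2\Delta g$. To find one, repeatedly cut off a minimal rooted subtree of weight at least $g$ from a spanning tree, and add the final remainder to the last group.

We also use the following published results. All graphs below have size $n^{O(1)}$.
\begin{enumerate}[(T1)]
\item \cite{LLR,AuR} If every cut has at least as many edges as the demand across it, then the demands can be routed fractionally with $O(h)$ flow on every edge.
\item \cite{CE} There are a constant $c_0$ and a polylogarithmic $\alpha_0$ with the following property. If $m$ unit demands can be routed fractionally with congestion $\eta\ge1$, then at least $m/(\eta\alpha_0)$ of them can be routed on single paths with congestion $c_0$.
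\item \cite{KRV} On a set of even size $N$, one can adaptively name $O(\log^2N)$ bisections so that, whichever perfect matching across each is returned, the union of the matchings has edge expansion at least $1/2$.
\item \cite{Hax} In a graph of maximum degree $\Delta$, any family of disjoint sets of at least $2\Delta$ vertices has an independent transversal.
\item \cite{CGGHK} Sample the vertices of a $\gamma$-vertex-connected $N$-vertex graph independently with probability $a$. If $\gamma a^2$ is at least a large constant times $\log N$, then the sample induces a connected graph with probability at least $1-1/N$.
\item \cite[Section 5]{RS} Let $S$ be a vertex set. Consider at least $3|S|/2$ disjoint connected sets that pairwise touch. Suppose that no separation $(U,W)$ of order less than $|S|$ has $S\subseteq U$ and one of these sets inside $W\setminus U$. Then, for every partition of $S$, there are disjoint connected sets whose intersections with $S$ are the parts.
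\item \cite{Can} There is a network with $m$ inputs, $m$ outputs and $O(m\log^2(m+1))$ edges that is strictly nonblocking. That is, given any disjoint input--output paths, every unused input can be joined to every unused output by a path disjoint from them.
\end{enumerate}

\subsection{Classes of Large Nodes}
\begin{lemma}\label{lem:cert}
For each node $B$ there is a connected multigraph $H_B$ of maximum degree $O(h^3)$ that uses only vertices and edges of $G[\Gamma_B]$, contains all terminals of $B$, and satisfies $|\delta_{H_B}(U)|\ge\min\{|Y_B\cap U|,|Y_B\setminus U|\}$ for all $U$.
\end{lemma}
\begin{proof}
Take two copies of every terminal, and consider a bisection of the copies. Move the copies back to $X_B$ along the paths of the families $M(B,A)$. This has congestion at most $2h$. It yields weights $a,b\le2h$ on $X_B$, one for each side, with equal totals. For every separation $(U,W)$ of $G[\Gamma_B]$, Lemma~\ref{lem:sep} gives
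\[
2h|U\cap W|+a(W\setminus U)+b(U\setminus W)\ge\min\{a(U),b(W)\}+a(W\setminus U)+b(U\setminus W)\ge a(X_B).
\]
By the max-flow min-cut theorem, there is an integral flow from $a$ to $b$ of congestion $2h$. Thus the two sides are perfectly matched by paths of congestion $4h$. Apply (T3), and let $H_B$ be the union, with multiplicities, of the paths of all $O(h^2)$ rounds.
\end{proof}

Let $H$ be the union, with multiplicities, of the graphs $H_B$ of the large nodes. At each vertex, the degree plus the number of terminals is at most some $\Delta=O(h^4)$. Moreover,
\begin{equation}\label{eq:cert}
\sum_{B\text{ large}}\min\{|Y_B\cap U|,|Y_B\setminus U|\}\le|\delta_H(U)|\qquad\text{for all }U.
\end{equation}

A polylogarithmic $\lambda$ is fixed in the proof of Lemma~\ref{lem:conn}. The threshold $\kappa$ is chosen last, and is larger than $2h\lambda$. A cut $U$ is \emph{small} if $|\delta_H(U)|<\lambda$. By~\eqref{eq:cert}, fewer than $\lambda$ terminals of a large node lie on one of the two sides of a small cut. We say that the node is on the other side. Two large nodes are in the same \emph{class} if they are on the same side of every small cut.

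\begin{lemma}\label{lem:order}
The classes can be ordered so that each class $\sigma$ has a set $U_\sigma$ with $|\delta_H(U_\sigma)|<h\lambda$ that misses fewer than $h\lambda$ terminals of $\sigma$ and contains fewer than $h\lambda$ terminals of earlier classes.
\end{lemma}
\begin{proof}
Given a family of at least two classes, take a small cut that separates two of them, and keep a side with at most half of the classes. Repeat until one class $\sigma$ remains. This takes fewer than $h$ steps. The intersection $U_\sigma$ of the kept sides has $|\delta_H(U_\sigma)|<h\lambda$. It contains most terminals of each node of $\sigma$, and a minority of the terminals of every other node in the family. Now~\eqref{eq:cert} gives both counts. Put $\sigma$ last, and order the other classes recursively. For the first class, take $U_\sigma=V(G)$.
\end{proof}

\subsection{Layers for One Class}\label{sec:layers}
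Fix a class $\sigma$. Its terminals lie in one component of $H$. In this subsection, $H$ denotes that component, and only the terminals of $\sigma$ are considered. Let $R$ be a large constant times $\alpha_0h^2$. Our goal is the following lemma.

\begin{lemma}\label{lem:layers}
There are a constant $c_2$ and polylogarithmic $d,\beta$ with the following property. Some graph $H''$ has a model of overlap $c_2$ in $H$, and each terminal $y$ is assigned to a vertex $\pi(y)$ whose branch set contains it, with at most $d$ terminals per vertex. The graph $H''$ has spanning subgraphs $L_1,\dots,L_R$ such that:
\begin{enumerate}[(i)]
\item each vertex has degree greater than one in at most one of them;
\item in each $L_i$, every terminal $y\in Y_B$, $B\in\sigma$, can send $1/|Y_B|$ units of flow from $\pi(y)$ to $\pi(y')$ for each $y'\in Y_B$, with total congestion at most $\beta$.
\end{enumerate}
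\end{lemma}

\paragraph{Clusters.}
The \emph{pins} of a set $W\subseteq V(H)$ are the terminals in $W$ and the ends in $W$ of the edges of $\delta_H(W)$. Let $b(W)$ be their number, which is positive for nonempty $W$. Put $\psi(b)=b(1+\ln b)$. Partition $V(H)$ into \emph{clusters} with $b(W)\le2\lambda$, so as to minimize $\sum_W\psi(b(W))$. Singletons are allowed, as $\lambda\ge\Delta$. Since $\lambda$ is polylogarithmic, $\ln(2\lambda)=o(h)$.

\begin{proposition}\label{prop:cluster}
\begin{enumerate}[(i)]
\item If a bipartition of a cluster splits its pins into $b_1\le b_2$ pins, then at least $b_1/h$ edges join the two parts. In particular, clusters are connected.
\item If $U$ is a union of clusters and $b(U)\le2\lambda$, then $\sum_{W\subseteq U}b(W)\le h\,b(U)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $e<b_1/h$ edges join the parts. The parts have $b_i+e\le2\lambda$ pins, and
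\[
\psi(b_1+e)+\psi(b_2+e)\le\psi(b_1+b_2)-b_1\ln2+2e(2+\ln(2\lambda))<\psi(b_1+b_2).
\]
This contradicts minimality. Every component of a cluster has a pin, so connectivity follows. For (ii), compare with the partition in which $U$ is one cluster. This gives $\sum b(W)\le\sum\psi(b(W))\le\psi(b(U))\le h\,b(U)$.
\end{proof}

\begin{lemma}\label{lem:gadget}
There is a polylogarithmic $\alpha$, independent of $\lambda$, with the following property. For each cluster $W$, the graph $H[W]$ contains a model of overlap $c_0+3$ of a multigraph $J_W$ with at most $2b(W)$ vertices, degrees at most $\alpha$, and edge expansion at least $1/\alpha$. Each pin is assigned to a vertex whose branch set contains it, with at most $\alpha$ pins per vertex.
\end{lemma}
\begin{proof}
Write $b=b(W)$. By Proposition~\ref{prop:cluster}(i) and (T1), any demands between pins that total at most one at each pin can be routed in $H[W]$ with congestion $\eta=O(\Delta h^2)$. Put $\theta=1/(\eta\alpha_0)$.

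Choose a polylogarithmic $g\ge\max\{\Delta,4h/\theta\}$ such that, for every $N$, some $g$-regular multigraph on $N$ vertices has all nontrivial eigenvalues at most $\theta g/8$ in absolute value. Powers of constant-degree expanders, with loops allowed, have this property. Put $g'=\max\{g,16\Delta\eta/\theta\}$. If $b<g'$, let $J_W$ be a single vertex with branch set $W$.

Otherwise, partition $W$ into $N$ connected groups with between $g$ and $2\Delta g$ pins. Place the $g$-regular multigraph on the groups, with the ends of its edges at distinct pins. By (T2), at least $\theta gN/2$ of its edges can be routed with congestion $c_0$.

In the graph of routed edges, repeatedly delete any cut of a component that has fewer edges than its smaller side has vertices. This deletes at most $N\log_2N\le\theta gN/4$ edges. Some remaining component $\cQ$ has average degree at least $\theta g/2$ and edge expansion at least $1$. By the expander mixing lemma, its average degree is at most $g|\cQ|/N+\theta g/8$. Thus $|\cQ|\ge\theta N/4$, and the groups of $\cQ$ hold at least $\theta b/(8\Delta)$ pins. Adding the path of each edge of $\cQ$ to one of its groups gives a model of $\cQ$ of overlap $c_0+1$.

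Partition $W$ a second time, into connected groups with between $g'$ and $2\Delta g'$ pins. Let each new group send one unit, evenly from its pins and evenly to the pins in $\cQ$. The demand at a pin is at most $16\Delta/(\theta g')\le1/\eta$, so it can be routed with congestion one. By integrality of single-commodity flow, there are disjoint paths, one from each new group, that end at pins in $\cQ$.

For each new group, attach a pendant vertex to the member of $\cQ$ in which its path ends. Its branch set is the new group together with the path, and the pins of the group are assigned to it. This defines $J_W$. Each member of $\cQ$ has at most $2\Delta g$ pendant neighbors, so the expansion is at least $1/(2\Delta g+2)$. We may take $\alpha=4\Delta g'$.
\end{proof}

\paragraph{Expansion of Small Sets.}
Form $H'$ from the disjoint union of the graphs $J_W$. For each edge of $H$ between two clusters, add an edge between the vertices to which its two pins are assigned. Then $H'$ has degrees at most $\Delta'=2\alpha$ and a model of overlap $c_0+3$ in $H$. We regard each terminal as lying at its assigned vertex. Since $\kappa$ is chosen last, we may assume that $|V(H')|\ge\kappa/\alpha\ge2\lambda$.

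\begin{proposition}\label{prop:sse}
Let $\varphi=1/(9h\alpha^2)$. For every $S\subseteq V(H')$,
\begin{align}
\sum_{B\in\sigma}\min\{|Y_B\cap S|,|Y_B\setminus S|\}&\le3\alpha^2|\delta_{H'}(S)|,\label{eq:term}\\
|\delta_{H'}(S)|&\ge\varphi\min\{|S|,|V(H')\setminus S|,\lambda\}.\label{eq:sse}
\end{align}
\end{proposition}
\begin{proof}
Put $x=|\delta_{H'}(S)|$. Move each $J_W$ entirely to the side that holds most of its vertices, and let $U$ be the union of the clusters that end on the side of $S$. At most $\alpha x$ vertices and $\alpha^2x$ pins move. Hence $|\delta_H(U)|\le2\alpha^2x$, and~\eqref{eq:term} follows from~\eqref{eq:cert}.

For~\eqref{eq:sse}, we may assume that $2\alpha^2x<\lambda$. Then $U$ is a small cut, so all nodes of $\sigma$ are on one side. By symmetry, let this be the complement of $U$. By~\eqref{eq:cert}, $b(U)\le2|\delta_H(U)|\le4\alpha^2x<2\lambda$. Proposition~\ref{prop:cluster}(ii) now gives $|S|\le\alpha x+2h\,b(U)\le9h\alpha^2x$.
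\end{proof}

Consider the lazy random walk on $H'$ that takes each incident edge with probability $1/(2\Delta')$. Its transition matrix $P$ is symmetric. Let $\ell$ be an even integer that is a large constant times $(\Delta'/\varphi)^2h$. Expansion of small sets makes walks spread out, as in~\cite{LS}. We prove the form that we need in Appendix~\ref{app:walk}.

\begin{lemma}\label{lem:walk}
Every entry of $P^\ell$ is at most $4/\lambda$.
\end{lemma}

The length $\ell$ does not depend on $\lambda$. This allows short walks to create high connectivity. Let $\gamma$ be a large constant times $R^2h$.

\begin{lemma}\label{lem:conn}
For a suitable polylogarithmic $\lambda$, there is a $\gamma$-vertex-connected simple graph $H''$ of polylogarithmic maximum degree with a model of overlap two in $H'$. Its vertices are the parts of a partition of $V(H')$ into sets of polylogarithmic size. Each part lies in its own branch set, and parts that are adjacent in $H'$ are adjacent in $H''$.
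\end{lemma}
\begin{proof}
Put $D=\lceil\gamma+2\gamma\Delta'^2/\varphi\rceil$, $z=8\ell^2D$ and $\lambda=16\Delta'^2z^2$. Partition $H'$ into connected parts with between $z$ and $2\Delta'z$ vertices.

Start an independent walk of length $\ell$ from every vertex. By symmetry of $P$, the expected number of walks through a vertex is at most $\ell+1$. By Lemma~\ref{lem:walk}, the expected number that start in one given part and end in another given part is at most one. Chernoff bounds give an outcome in which all these numbers are at most $3\ell$ and $\ell$, respectively.

Say that two walks conflict if they share a vertex, or if they have the same starting part and the same ending part. Each walk conflicts with at most $4\ell^2$ others. Split the walks from each part into $D$ sets of size at least $8\ell^2$, and apply (T4). We obtain pairwise disjoint walks, $D$ from each part, and those from one part end in distinct parts.

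The branch set of a part is the part together with its $D$ walks. Join two parts in $H''$ if they are adjacent in $H'$, or if a chosen walk of one ends in the other. The overlap is two, the minimum degree is at least $D-1$, and the maximum degree is polylogarithmic.

Suppose that deleting fewer than $\gamma$ vertices of $H''$ leaves two nonempty sides with no edge between them. Each side has at least $D-\gamma$ parts. By~\eqref{eq:sse}, at least $\varphi(D-\gamma)z\ge2\gamma\Delta'^2z$ edges of $H'$ leave the union of the parts of one side. All of them end in deleted parts. But fewer than $2\gamma\Delta'^2z$ edges meet the deleted parts, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
Take $H''$ from Lemma~\ref{lem:conn}, let $\Delta''$ be the polylogarithmic bound on its degrees, and put $c_2=2(c_0+3)$. Let $\pi(y)$ be the part that contains $y$.

Color the vertices of $H''$ independently and uniformly with $2R$ colors. By (T5), and since all degrees are at least $\gamma$, with probability at least $1/2$ every color class is connected and dominating. In that case, for $i\le R$, choose a spanning tree $T_i$ that depends only on color class $i$ and in which all other vertices are leaves. Let $L_i$ consist of $T_i$ and all edges whose two ends have colors in $\{i,R+i\}$. This gives (i).

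We compare cuts by counting them through the tree, as in~\cite{Kar}. Condition on color class $i$. A cut is determined by the edges of $T_i$ that cross it, so at most $n^{O(j)}$ cuts contain $j$ tree edges. Suppose that such a cut has $m$ edges in $H''$. It contains a matching of at least $m/(2\Delta'')$ edges. Each of these lies in $L_i$ with probability at least $1/(4R^2)$, independently. If $m$ is at least a large constant times $j\Delta''R^2h$, then a Chernoff bound shows that at least $m/(16\Delta''R^2)$ of them do, with failure probability small enough for a union bound over all cuts and all $i$. For smaller $m$, the $j$ tree edges already number $\Omega(m/(\Delta''R^2h))$.

Fix a coloring in which each $L_i$ keeps a $1/h^{O(1)}$ fraction of every cut of $H''$. Each edge of $H''$ represents at most $h^{O(1)}$ edges of $H'$. The demand of (ii) across a cut is at most twice the left side of~\eqref{eq:term}. It is therefore at most $h^{O(1)}$ times the size of the cut in $L_i$. Now (T1) and the bounds on degrees and terminals per vertex give (ii).
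\end{proof}

\subsection{Rerouting Paths Through a Switch}
Here an \emph{expander} is a graph of minimum degree at least two and constant maximum degree in which every set $S$ of at most half the vertices has $\Omega(|S|)$ outside neighbors. The next lemma lets a few paths cross a switch while damaging little of it.

\begin{lemma}\label{lem:reroute}
For every polylogarithmic $N$ there are polylogarithmic $T$ and $f$ with the following property. Let $F$ contain a spanning expander and $N+1$ disjoint subgraphs, each with $O(T^2)$ vertices and a clique minor of order $T$. Suppose that $F$, with at most $N$ vertices removed, has a model of overlap one in a graph $H^*$. Let $\cP$ be a family of at most $N$ disjoint paths in $H^*$. Then there are disjoint paths with the same pairs of ends that use only vertices of $\cP$ and of the model, and that meet at most $f-N$ branch sets.
\end{lemma}
\begin{proof}
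Let $T$ be a large constant times $Nh$. One clique minor is intact. It gives $T$ disjoint, connected, pairwise touching \emph{clique sets} in $H^*$. Choose a representative vertex of $F$ for each of them.

Call a path of $\cP$ \emph{long} if it meets more than $2T$ branch sets. From each end of a long path, take the shortest subpath that meets $T$ branch sets, and call it a \emph{stub}. The two stubs of a path are disjoint.

After $r$ vertices are deleted from an expander, any two sets of size at least a large constant times $r$ are joined by a path with $O(h)$ vertices. Indeed, the balls around both sets grow geometrically until each holds more than half of the vertices. Hence, for each stub, we can greedily find $4N+1$ disjoint paths in the surviving part of $F$, with $O(h)$ vertices each, from vertices whose branch sets meet the stub to representatives. Call the union of the branch sets along such a path a \emph{connector}.

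Let $J$ be the subgraph of $H^*$ induced by the stubs, the connectors, the clique sets, and the paths of $\cP$ that are not long. It meets $O(T^2+NT+N^2h)$ branch sets, which determines $f$. It suffices to find the new paths in $J$.

Let $Z$ be the set of ends of $\cP$. Among the separations $(U,W)$ of $J$ with $Z\subseteq U$ and with some clique set inside $W\setminus U$, choose one of minimum order. Put $S=U\cap W$. The separation $(Z,V(J))$ shows that $|S|\le2N$. All clique sets that avoid $S$ lie in $W\setminus U$, and there are at least $T-2N\ge3|S|/2$ of them. By minimality, they satisfy the hypothesis of (T6) for $S$ in $J[W]$.

Every stub meets $S$. Otherwise it would lie in $U\setminus W$. But one of its $4N+1$ connectors avoids $S$ and leads to a clique set that avoids $S$, which is impossible.

A path of $\cP$ that avoids $S$ is therefore not long. It lies in $U\setminus W$, and we keep it. From every other path, keep the subpaths from its two ends to their first vertices $v,v'$ in $S$, where possibly $v=v'$. These subpaths lie in $J[U]$. Apply (T6) to the partition of $S$ into the sets $\{v,v'\}$ and singletons. The resulting disjoint connected sets in $J[W]$ complete the paths.
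\end{proof}

\subsection{Proof of Theorem~\ref{thm:switch}}
\paragraph{Parameters.}
Take $c_2,d,\beta$ from Lemma~\ref{lem:layers}. Let $d_0$ be three more than the degree bound of our expanders, and put $c_1=c_2(c_0+3d_0)$ and $N=(c_1+2d_0)h\lambda$. Take $T$ and $f$ from Lemma~\ref{lem:reroute}. Put $p'=\min\{1/\beta,1/(4d)\}$ and $p=p'/(dfh^3)$. Finally, let $\kappa$ be a polylogarithmic number that is sufficiently large in terms of all these parameters.

\paragraph{Candidates.}
The blocks are the fibers of the maps $\pi$ of all classes. Sample each terminal independently with probability $p$. A sampled terminal is a candidate if its block has at most two sampled terminals. As $pd\le1/4$, this gives part (i) of the theorem.

Take a second, independent sample with probability $p'$. A terminal that is the only member of this sample in its block is a \emph{helper}. A terminal that is both a candidate and a helper is treated as two objects. The set $Y_B$ meets at least $|Y_B|/d$ blocks. Hence, w.h.p., every large node $B$ has at least $p'|Y_B|/(4d)$ helpers and at most $2p|Y_B|$ candidates.

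In Lemma~\ref{lem:layers}(ii), each terminal sends at most one unit through a vertex. Since $p,p'\le1/\beta$, w.h.p.\ the flows sent by the terminals of both samples have congestion $O(h)$ in every layer of every class. We assume that these events hold.

\paragraph{The Graph of a Switch.}
Suppose that $B$ has $m$ candidates. Take $f+1$ disjoint copies of the network of (T7). For each $j\le m$, add a \emph{bus} vertex adjacent to the $j$th input and the $j$th output of every copy. Add $N+1$ disjoint cliques of order $T$. Make the graph subcubic by replacing each vertex with a path. The result has $O(fmh^2+NT^2)$ vertices.

Identify one vertex of the $j$th bus path with the $j$th candidate, and all other vertices with distinct helpers. There are enough helpers by the choice of $p$ and $\kappa$. Add an expander on all candidates and helpers of $B$. The resulting graph $F_B$ has degrees at most $d_0$.

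\paragraph{Embedding One Class.}
Regard the edges of the graphs $F_B$, $B\in\sigma$, as unit demands. The two ends of a demand send their flows to the same distribution. Hence all demands can be routed fractionally in any layer with congestion $O(h)$.

Apply (T2) in $L_1,L_2,\dots,L_R$ in turn, each time to the demands not yet routed. Every layer routes an $\Omega(1/(h\alpha_0))$ fraction of them, so none remains at the end. By Lemma~\ref{lem:layers}(i), a vertex of $H''$ is an inner vertex of at most $c_0$ paths. It is an end of at most $3d_0$. The paths therefore lift to paths of congestion $c_1$ in $H$ between the corresponding terminals.

Let $H^*$ be obtained from the whole of $H$ by replacing each vertex with a clique of $c_1$ copies, and joining all copies of adjacent vertices. The paths of one class become disjoint paths in $H^*$, which we call \emph{strands}.

Orient $F_B$ so that every vertex has an outgoing edge; this is possible because the minimum degree is at least two. The branch set of a vertex is the union of the strands of its outgoing edges. Copies of one vertex are adjacent, so this is a model of $F_B$ of overlap one. It remains a model if strands are replaced by disjoint paths with the same ends. To \emph{delete} a vertex of $F_B$ is to drop the strands of its branch set. The other branch sets still form a model of the remaining graph.

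\paragraph{Separating the Classes.}
We process the classes in the order of Lemma~\ref{lem:order}, and keep the surviving strands of the processed classes pairwise disjoint. Let $\sigma$ be the next class, and identify $U_\sigma$ with the set of its copies in $H^*$.

In any family of disjoint paths, at most $c_1h\lambda$ paths meet both $U_\sigma$ and its complement. A terminal is an end of at most $2d_0$ strands. Consequently, at most $N$ strands of $\sigma$ are not contained in $U_\sigma$. Delete the vertices that own them. For the same reasons, the family $\cP$ of current strands of earlier classes that meet $U_\sigma$ has at most $N$ members. No other earlier strand meets a surviving strand of $\sigma$.

For each $B\in\sigma$ in turn, apply Lemma~\ref{lem:reroute} to $F_B$ and $\cP$. Replace $\cP$ by the new paths, and delete the vertices of $F_B$ whose branch sets they meet. The new paths use only vertices of the old paths and of the model of $F_B$. So they avoid all other earlier strands, and the surviving strands of the nodes of $\sigma$ already handled. When $\sigma$ is finished, the invariant holds again.

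Each $F_B$ loses at most $f$ vertices, all of them while its own class is processed. Later steps only reroute its strands.

\paragraph{Operating the Switches.}
At the end, all surviving branch sets are disjoint in $H^*$. For each large node, one of the $f+1$ nonblocking networks is intact. A candidate is a port if its bus path is intact, which excludes at most $f$ candidates.

A single port is served within its own branch set. Two ports $j,j'$ are joined through their buses and a path from input $j$ to output $j'$ of the intact network, chosen disjoint from all earlier paths by (T7). These connections are disjoint in $H^*$, so they project to paths of congestion at most $c_1$ in $G$. This proves part (ii).\qed

\section{General Capacities}\label{sec:gen}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be the constant of Theorem~\ref{thm:core}. Merge parallel edges, and subdivide each edge by a vertex that carries its capacity. We obtain at most $n^2$ vertices, with vertex capacities $u_v\ge c$ only.

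Let $u_0=\Theta(\log n)$ be the capacity required by the algorithm of~\cite{AAP}. With probability $1/2$, run that algorithm on the vertices with $u_v\ge u_0$, representing each vertex by an arc. It is $O(\log n)$-competitive against the optimal paths that use only such vertices.

At most $n^2u_0$ other optimal paths exist. With probability $1/2$, replace each vertex $v$ by a clique of $\lfloor\min\{u_v,n^2u_0\}/c\rfloor$ copies, and join all copies of adjacent vertices. Move each end of each request to an independent uniformly random copy, and run the algorithm of Theorem~\ref{thm:core} on this graph. Its paths project to a feasible routing.

It remains to lift the other optimal paths to this graph. Spreading their inner vertices evenly puts at most $2c$ of them on each copy. Their ends put $O(c)$ on each copy in expectation, and hence $O(\log n)$ w.h.p. We take the parameter $n$ of Theorem~\ref{thm:core} to be a sufficiently large fixed power of the present $n$. Then it bounds the number of vertices, and w.h.p.\ the lifted paths have congestion at most $h$. So the second algorithm accepts a $1/\log^{O(1)}n$ fraction of their number in expectation.
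\end{proof}

\section{Open Problems}
We leave three questions. (i)~Does vertex capacity two already allow a polylogarithmic ratio? (ii)~Does some constant capacity allow the ratio $O(\log n)$? (iii)~Can the guarantee of Theorem~\ref{thm:main} be achieved in polynomial time?

\appendix
\section{Proof of Lemma~\ref{lem:sep}}\label{app:sep}
Take a smallest $X$ whose removal leaves components of size at most $|\Gamma|/2$. It is nonempty because $\Gamma$ is connected. Suppose that $(U,W)$ violates the inequality, and assume by symmetry that $|U\setminus W|\le|\Gamma|/2$. The set $(X\setminus U)\cup(U\cap W)$ is smaller than $X$. Each component left by its removal lies in $U\setminus W$, or lies in $W\setminus U$ and avoids $X$. In both cases it has at most $|\Gamma|/2$ vertices, a contradiction.\qed

\section{Proof of Lemma~\ref{lem:pack}}\label{app:pack}
Give a resource $r$ with current total load $L(r)$ the price $x(r)=(2^{L(r)}-1)/n^2$. A route with loads $\ell(r)$ costs $\sum_r\ell(r)x(r)$. Algorithm \pack\ admits a request if it has a route of cost less than one, and assigns it such a route.

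Every route has $\ell(r)\le2$ and $\sum_r\ell(r)\le4+3hn\le n^2$. Since $2^\ell-1\le3\ell/2$ on $[0,2]$, an admission increases the sum of the prices by at most
\[
\tfrac32\sum_r\ell(r)\bigl(x(r)+n^{-2}\bigr)\le3 .
\]
After $a$ admissions, the prices therefore sum to at most $3a$.

Each resource in the fixed part of an assigned route had price less than one, and its load grows by at least one. There are at most $n^2$ resources, so $a=O(n^2h)$. Thus $2^{L(r)}\le3an^2+1$, and $L(r)=O(h)$.

Under the final prices, every route of a request that was not admitted costs at least one. The $m$ given random routes have total expected cost at most $3a\Lambda$. Hence $m-a\le3a\Lambda$.\qed

\section{Proof of Lemma~\ref{lem:walk}}\label{app:walk}
Let $x$ be a probability vector with $\|x\|^2\ge4/\lambda$, and put $y_v=\max\{x_v-1/\lambda,0\}$. Then $\|y\|^2\ge\|x\|^2-2/\lambda\ge\|x\|^2/2$, and $y$ has fewer than $\lambda$ nonzero entries. Applying~\eqref{eq:sse} to the level sets of $y^2$ gives $\sum_{uv}|y_u^2-y_v^2|\ge\varphi\|y\|^2$, where the sum is over the edges of $H'$. By the Cauchy--Schwarz inequality,
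\[
\sum_{uv}(x_u-x_v)^2\ge\sum_{uv}(y_u-y_v)^2\ge\frac{\varphi^2}{2\Delta'}\|y\|^2\ge\frac{\varphi^2}{4\Delta'}\|x\|^2 .
\]
The eigenvalues of $P$ lie in $[0,1]$. Therefore
\[
\|Px\|^2\le x^{\top}Px=\|x\|^2-\frac1{2\Delta'}\sum_{uv}(x_u-x_v)^2\le\Bigl(1-\frac{\varphi^2}{8\Delta'^2}\Bigr)\|x\|^2 .
\]
Since $P$ never increases norms, every column of $P^{\ell/2}$ has squared norm at most $4/\lambda$. Each entry of $P^\ell$ is the inner product of two such columns.\qed

\end{document}
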